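\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title{On Kazhdan-Lusztig bases for complex reflection groups}
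\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cells of a finite Coxeter group are defined by the Kazhdan-Lusztig basis of its Hecke algebra. Complex reflection groups also have Hecke algebras, and Bonnaf\'e and Rouquier have defined cells for them, but without an underlying basis. We construct canonical integral bases for the cyclotomic Hecke algebras of all complex reflection groups. They include the Kazhdan-Lusztig basis, and they realise the cells of Bonnaf\'e and Rouquier as modules over the Hecke algebra. As an application we obtain an analogue of Rhoades' theorem on the long cycle which holds for every partition and has no lower-order terms.
\end{abstract}

\section{Main Results}

Subsets of the Kazhdan-Lusztig (KL) basis \cite{KL} span ideals in the Hecke algebra of a finite Coxeter group, and so give canonical bases of many representations. For $S_n$ these are the Specht modules $S^\lambda$. Rhoades showed that the long cycle permutes the KL basis of $S^\lambda$ up to sign when $\lambda$ is a rectangle \cite{Rh}. Gossow and Yacobi extended this to all shapes and all separable permutations, at the cost of lower-order terms \cite{GY1,GY2}.

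A complex reflection group $W$ has a braid group and a Hecke algebra \cite{BMR}, but not the Coxeter combinatorics from which the KL basis is built. Extending this basis and its cells to such groups is part of the programme of Bonnaf\'e and Rouquier \cite[Introduction]{BR}. They define \emph{Calogero-Moser (CM) cells}, which are subsets of $W$ with attached representations of $W$. These were identified with KL cells for symmetric groups in \cite{BGW} and for dihedral groups with equal parameters in \cite{BG}. To our knowledge no analogue of the basis itself was known for general $W$. We construct one.

Let $W$ act on $V$, and let $\cH$ be a cyclotomic Hecke algebra of $W$. It is defined over $A=\cO[q^{\pm1}]$, where $\cO$ is a ring of cyclotomic integers, and we put $\cH_\bC=\cH\otimes_\cO\bC$. Let $\tX$ be the universal cover of $X=V^\reg\times V^{*\reg}$. We will identify $\cH_\bC$, specialised at $q=e^{2\pi ik}$, with the space of solutions of a Knizhnik-Zamolodchikov (KZ) equation
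$$dY=k\,\Theta\,Y$$
on $\tX$ with values in $\bC W$. Write $Y(z;k)h$ for the value at $z$ of the solution attached to $h$. We call $h$ \emph{pure} at $z$ if, for some $F\in\bC$, the vector
$$e^{-kF}\,Y(z;k)h$$
has a non-zero limit as $k\to\infty$ in the half-plane $\Re k\geq1$.

\begin{Theorem}\label{thm:basis}
Let $W$ be any complex reflection group. There is a dense open subset of $\tX$, whose components we call \emph{chambers}, with the following properties.
\begin{enumerate}
\item For $z$ in a chamber, $\cH$ has an $A$-basis $\{C_w\mid w\in W\}$ of elements which are pure at $z$. Every element pure at $z$ has the form $aq^nC_w$ with $a\in\bC^\times$. Up to order and units of $A$, the basis depends only on the chamber.
\item Multiplication by a braid carries the basis of each chamber to the basis of a chamber. After rescaling by units, the bases on the two sides of a generic point of a wall differ by a unitriangular matrix with entries in $\cO$.
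\end{enumerate}
\end{Theorem}

We call $\{C_w\}$ the \emph{canonical basis} of the chamber. By (2), every braid acts on it by a monomial matrix times a product of unitriangular matrices, one for each wall it crosses. The most important chambers are the \emph{limit chambers}, which contain $(x,ty)$ for all $(x,y)$ in an open set and all small $t>0$ (Section \ref{sect:limit}).

\begin{Theorem}\label{thm:KL}
If $W$ is a Coxeter group with positive integer weights, then the KL basis is the canonical basis of a limit chamber.
\end{Theorem}

The full twist $\pi$ is central in $\cH$, and acts semisimply on $\cH\otimes_A\bC(q)$ with eigenvalues $q^{-\omega}$, $\omega\in\bZ$. Let $I_\omega$ be the intersection of $\cH$ with the sum of the eigenspaces for $\omega'\geq\omega$. These are two-sided ideals, and we put $\gr\cH=\bigoplus_\omega I_\omega/I_{\omega+1}$.

\begin{Theorem}\label{thm:cells}
Let $\{C_w\}$ be the canonical basis of a limit chamber.
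\begin{enumerate}
\item Each $I_\omega$ is spanned by a subset of $\{C_w\}$.
\item If $\Gamma$ is a right (resp.\ left) CM cell, then $\{C_w\mid w\in\Gamma\}$ spans a right (resp.\ left) $\cH$-submodule of $\gr\cH$. At $q=1$ it affords the CM cellular character of $\Gamma$.
\item The two-sided CM cell of a family $\cF$ spans a sub-bimodule of $\gr\cH$. At $q=1$ it affords $\bigoplus_{E\in\cF}\operatorname{End}(E)$.
\end{enumerate}
\end{Theorem}

Finally we return to the long cycle. Let $g\in W$ have an eigenvector $x\in V^\reg$ with eigenvalue $e^{2\pi i/d}$, and let $\beta$ be the braid given by the path $e^{i\varphi}x$, $0\leq\varphi\leq2\pi/d$.

\begin{Theorem}\label{thm:cycle}
There is a chamber whose canonical basis, suitably normalised, satisfies
$$\beta\,C_w\,\beta^{-1}=C_{gwg^{-1}}\qquad(w\in W),$$
and for which parts (1) and (3) of Theorem \ref{thm:cells} hold.
\end{Theorem}

In particular, for \emph{every} partition $\lambda$ we obtain a canonical basis of $S^\lambda\otimes S^\lambda$ which the long cycle permutes (Corollary \ref{cor:csp}).

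We make no positivity claims. We also do not prove that the modules in Theorem \ref{thm:cells} have no smaller submodules spanned by basis elements, although this is automatic when the cellular character is irreducible.

Our equation is the vector form of the eigenvalue problem for Dunkl operators \cite{DO}, and its relation to $\cH$ goes back to \cite{BMR,GGOR}. The link between asymptotics of KZ equations and crystals is due to Varchenko \cite{Va}; see also \cite{Xu}. To obtain a basis, and not only its crystal limit, we use a shift operator in the spirit of \cite{Op,BC} to get a difference equation in $k$, and then take Birkhoff's canonical solutions \cite{Bi}. The dependence on a chamber resembles that of $K$-theoretic stable bases on a slope \cite{GN}.

\section{Background}

\subsection{Hecke algebras}
Fix a $W$-invariant Hermitian form on $V$. For each reflecting hyperplane $H$ choose a linear form $\alpha_H$ with kernel $H$ and a normal vector $\alpha_H^\vee$. The pointwise stabiliser of $H$ is generated by a reflection $s_H$ of determinant $\zeta_H=e^{2\pi i/e_H}$. We view the braid group $B$ as the group of deck transformations of the universal cover of $V^\reg/W$. It is generated by the lifts $\sigma_H$ of $s_H$ which rotate by $2\pi/e_H$ about $H$.

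Fix integers $m_{H,j}$, $0\leq j<e_H$, constant on $W$-orbits of hyperplanes, with $\sum_jm_{H,j}=0$. Let $\cO$ be the ring generated by the $\zeta_H$, and let $\cH$ be the quotient of $A[B]$ by the relations
\begin{equation}\label{eq:hecke}
\textstyle\prod_j\,(\sigma_H-\zeta_H^{\,j}q^{m_{H,j}})=0.
\end{equation}
Every cyclotomic Hecke algebra has this form after adjoining a root of $q$ and rescaling the generators. At $q=1$ we recover $\cO W$. We use the theorem that $\cH$ is a free $A$-module of rank $|W|$. It was conjectured in \cite{BMR} and proved by many authors; see \cite{Ts} and the references there.

\subsection{Gaudin operators and cells}
Give $\bC W$ the inner product for which $W$ is orthonormal, and write $L(a)$ and $R(a)$ for left and right multiplication. Let $\varepsilon_{H,j}\in\bC\langle s_H\rangle$ be the idempotent for the eigenvalue $\zeta_H^{\,j}$, and put
$$a_H=-e_H\textstyle\sum_jm_{H,j}\varepsilon_{H,j},\qquad\Omega=\sum_Ha_H.$$
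The element $\Omega\in\cO W$ is central and self-adjoint. Its eigenvalues are rational, by taking traces, and hence are integers. Write $e_\omega$ for its spectral projections. For $(x,y)\in X$ let $M$ be the diagonal operator on $\bC W$ with entries $M_w=\langle x,wy\rangle$. Define
$$\theta=\sum_HL(a_H)\,d\log\alpha_H(x)+\sum_HR(a_H)\,d\log\langle\alpha_H^\vee,y\rangle,\qquad\Theta=dM+\theta.$$
These forms are closed and $W\times W$-equivariant, and $\theta$ has zero diagonal. On the Euler field of either factor of $X$, the form $\Theta$ takes the value $M+\Omega$.

We have $\theta\wedge\theta=0$ by \cite[\S4]{BMR}. If a reflection $s$ fixes $H$, then $M_w-M_{sw}$ is a constant multiple of $\alpha_H(x)\langle\alpha_H^\vee,wy\rangle$, so the $(sw,w)$ entry of $\theta$ is a multiple of $d\log(M_w-M_{sw})$. Hence $\theta\wedge dM+dM\wedge\theta=0$. Thus the components of $\Theta$ commute, and the equation
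\begin{equation}\label{eq:KZ}
d\Psi=(dM+k\theta)\Psi
\end{equation}
is integrable for all $k$. The $x$-components of $\Theta$ are the \emph{Gaudin operators} of \cite{BR}.

Let $X^\circ\subset X$ be the Zariski open set where $\Theta$ has simple joint spectrum. The joint eigenlines form a covering $\Sigma\to X^\circ$. For $\tau\gg0$ the point $(\tau x,y)$ lies in $X^\circ$, and there the eigenlines are spanned by vectors $w+O(1/\tau)$. We label the sheets of $\Sigma$ by $W$ by continuing along a path from such a point, and write $p_w$ for the eigenvalue of $\Theta$ on the sheet $w$.

\begin{Lemma}\label{lem:gaudin}
(a) The Gaudin operators have a cyclic vector at each point of $X$, and $\Sigma/(W\times W)$ is connected.

(b) Locally on $X^\circ$ there is a holomorphic eigenframe $E=(\psi_w)$ such that $N=E^{-1}dE$ has entries $N_{uw}=\gamma_{uw}(p_u-p_w)$, for a holomorphic matrix $\gamma$ with zero diagonal. Each $\psi_w$ is unique up to a constant.
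\end{Lemma}
\begin{proof}
(a) Fix $x$, and identify $f\in\bC[V^*]$ with the function $y\mapsto\sum_wf(wy)w$. The Gaudin operator in the direction $\xi\in V$ acts on $f$ by multiplication by $\xi$ plus an element of $\bC W$. By induction on degree, $\bC[V^*]$ is free of rank one over the polynomial ring in these operators. Evaluation at a regular $y$ identifies $\bC W$ with the fibre of this module over $Wy$, which gives a cyclic vector. Moreover $\bC[V^*]^W$ acts by polynomials in the Gaudin operators, with coefficients regular in $x$. So $x$ and the joint eigenvalue identify $\Sigma/(1\times W)$ with a Zariski open subset of $V^\reg\times V^*$.

(b) In any eigenframe, $d\Theta=0$ gives $N_{uw}\wedge(p_u-p_w)=0$. This is the claim for $u\neq w$. Then $dN_{ww}=-\sum_uN_{wu}\wedge N_{uw}=0$, so we can rescale $\psi_w$ to make $N_{ww}=0$.
\end{proof}

For generic $x$, decompose $\bC W=\bigoplus_\lambda E_\lambda$ into generalised eigenspaces for the $x$-components of $\theta$. These are right ideals, and their characters are the \emph{CM cellular characters}. Continue the sheet $w$ to $(x,ty)$ and let $t\to0$. Its eigenvalue tends to a joint eigenvalue $\lambda_w(x)+\mu_w(y)$ of $\theta$. The \emph{right} and \emph{left CM cells} are the fibres of $w\mapsto\lambda_w$ and $w\mapsto\mu_w$. All constituents of $E_\lambda$ lie in a single \emph{CM family}, that is, a block of the restricted rational Cherednik algebra. The \emph{two-sided CM cell} of a family is the union of the corresponding right cells. For these facts see \cite[Introduction]{BR}; as there, the labelling of cells by elements of $W$ depends on the path.

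\subsection{Asymptotic analysis}
We need uniform versions of two classical results, so we include the proofs.

\begin{Lemma}\label{lem:ray}
Consider $f'=(D+N(s))f$ for $s\geq0$. Suppose that $D$ is diagonal, $D_{11}=0$, $\Re D_{ii}\geq\delta>0$ for $i\neq1$, $N_{11}=0$, and $\|N(s)\|\leq K/(\tau+s)$ with $\tau\geq8K/\delta$. Then a unique solution tends to $e_1$, and every bounded solution is a multiple of it. It depends holomorphically on parameters, and $f(0)=a(e_1+v)$ with
$$\|v\|\leq8K/(\delta\tau),\qquad|\log a|\leq8K^2/(\delta\tau).$$
\end{Lemma}
\begin{proof}
Write $f=a(e_1+v)$ with $v\perp e_1$. Then $a'/a=(Nv)_1$, and $\|v\|'\geq\delta\|v\|-3K/(\tau+s)$ when $\|v\|\leq1$. So the condition $\|v\|\leq8K/(\delta(\tau+s))$ persists as $s$ decreases. Impose $f(s_0)=e_1$ and let $s_0\to\infty$ to get a solution with the stated bounds. A non-zero solution with $f_1(0)=0$ stays in the region $\|v\|\geq1$ and grows exponentially. This gives uniqueness, and then Montel's theorem gives holomorphy.
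\end{proof}

\begin{Lemma}[cf.\ \cite{Bi}]\label{lem:birkhoff}
Let $r$ be an invertible diagonal matrix with $r_1=1$ and no entry in the interval $(0,1)$. Let $Q(k)=O(k^{-2})$ be holomorphic at $\infty$. Then $f(k+1)=(r+Q(k))f(k)$ has a holomorphic solution on a right half-plane which tends to $e_1$ as $k\to\infty$. It varies continuously, or holomorphically, with $(r,Q)$ as long as
\begin{equation}\label{eq:gap}
|e^{-p}-r_i|\geq\delta\min(p,1)\qquad(p>0)
\end{equation}
holds for all $i$ with a fixed $\delta>0$.
\end{Lemma}
\begin{proof}
The matrix $Q$ is the Laplace transform of an entire function with $\|\hat Q(p)\|\leq Kpe^{Kp}$ for $p\geq0$. Put $f=e_1+\int_0^\infty e^{-kp}u(p)\,dp$. We must solve
$$u(p)=(e^{-p}-r)^{-1}\Big(\hat Q(p)e_1+\int_0^p\hat Q(p-p')u(p')\,dp'\Big).$$
By (\ref{eq:gap}) this is a Volterra equation with source $O(e^{K'p})$ and kernel $O(e^{K'(p-p')})$. Iteration gives a solution of exponential growth, uniformly in the parameters. Now apply the Riemann-Lebesgue lemma and dominated convergence.
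\end{proof}

We quote two more facts.
\begin{itemize}
\item[(S)] \cite{BJL} Let $M$ be diagonal, with entries having distinct real parts, and let $N$ have zero diagonal. For each $j\in\bZ$, the equation $d\Psi/d\tau=(M+N/\tau)\Psi$ has a fundamental solution with $\Psi e^{-\tau M}\to1$ as $\tau\to\infty$ in $j\pi\leq\arg\tau\leq(j+1)\pi$.
\item[(C)] (Carlson, \cite[\S5.8]{Ti}) A holomorphic function of exponential type on a closed half-plane, which decays exponentially at both ends of the boundary, is zero.
\end{itemize}

\section{The Hecke algebra as a space of solutions}

In this section we define $Y(z;k)$ and find a difference equation for it.

For $y\in V^{*\reg}$ put
$$D_w(y)=\{\xi\in V\mid\Re\langle\xi,uy\rangle>\Re\langle\xi,wy\rangle\text{ for all }u\neq w\}.$$
This is an open convex cone in $V^\reg$, and it contains the Hermitian dual of $-wy$. Let $\cD=\{(x,y)\in X\mid x\in D_1(y)\}$.

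\begin{Lemma}
There is a unique solution $\Psi_1$ of (\ref{eq:KZ}) on $\cD$ such that $e^{-M_1}\Psi_1\to1\in W$ along every ray $(x+s\xi,y)$ with $\xi\in D_1(y)$. It is entire in $k$.
\end{Lemma}
\begin{proof}
Fix $\xi$, and let $y$ vary in a small set on which $\xi\in D_1(y)$. Lemma \ref{lem:ray}, applied far out on each ray, defines a holomorphic function $\Psi_1=e^{M_1}f$ which solves (\ref{eq:KZ}) in the direction $\xi$, with $f=1+O(1/s)$. Let $\eta$ be a constant vector field on $X$. By integrability, the covariant derivative of $\Psi_1$ along $\eta$ also solves (\ref{eq:KZ}) in the direction $\xi$. Divided by $e^{M_1}$, it equals
$$\partial_\eta f-\partial_\eta(M-M_1)f-k\theta(\eta)f.$$
This is bounded on each ray, and its coefficient of $1$ tends to zero. So it vanishes by Lemma \ref{lem:ray}. The bounds in that lemma give $f\to1$ along all other rays in $D_1(y)$, so $\Psi_1$ is independent of $\xi$.
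\end{proof}

The set $\cD$ and the solution $\Psi_1$ are invariant under the diagonal action of $W$. Both projections of $\cD$ have convex fibres and are homotopy equivalences. Fix a component $\widetilde\cD$ of its preimage in $\tX$. We may then identify the deck group of $\tX\to X/(W\times W)$ with $B\times B$, so that the diagonal is the stabiliser of $\widetilde\cD$. Continue $\Psi_1$ from $\widetilde\cD$ to $\tX$.

The group $B\times B$ acts on solutions, and the diagonal fixes $\Psi_1$. The local exponents along $H$ are $-ke_Hm_{H,j}$, so the first factor satisfies (\ref{eq:hecke}) with $q=e^{2\pi ik}$. This holds for generic $k$ by the local form of the solutions, and then for all $k$ by continuity. Hence
$$\Psi(z;k)h:=(h\Psi_1)(z)$$
defines a linear map $\Psi(z;k)$ from the specialised Hecke algebra to $\bC W$, and $(b,b')\in B\times B$ acts by $h\mapsto bhb'^{-1}$. We regard $\Psi(z;k)$ as a matrix using a fixed basis of $\cH$. Note that $\Psi(tx,y;k)=\Psi(x,ty;k)$. Finally put
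$$Y(x,y;k)=\Psi(x,ky;k).$$
It is a function of $\log k$ and satisfies $dY=k\Theta Y$. In the definition of purity we use the principal branch.

\begin{Proposition}\label{prop:braids}
For $(x,y)\in\tX$ and $\varphi\in\bR$ there are braids $b_w^\varphi$ lifting $w\in W$ such that, locally uniformly in $(x,y,\varphi)$,
\begin{align}
\Psi(\tau x,e^{i\varphi}y;k)\,b_w^\varphi&=e^{\tau e^{i\varphi}M_w+O(|k|^2/\tau)}\big(w+O(|k|/\tau)\big)&&(\tau\gg1+|k|),\label{eq:far1}\\
Y(\tau x,y;k)\,b_w^\varphi&=e^{k\tau M_w+O(|k|/\tau)}\big(w+O(1/\tau)\big)&&(\tau\gg1,\ \arg k\text{ near }\varphi).\label{eq:far2}
\end{align}
They form an $A$-basis of $\cH$, and $\Psi(z;k)$ is always invertible.
\end{Proposition}
\begin{proof}
Choose $\xi_w\in D_w(e^{i\varphi}y)$ so that the ray $x+s\xi_w$ avoids the hyperplanes, which have real codimension two. The lift of $(x+s\xi_w,e^{i\varphi}y)$ eventually lies in $(b,1)\widetilde\cD$ for a braid $b=b_w^\varphi$ lifting $w$. Lemma \ref{lem:ray} on the ray $\tau x+s\xi_w$ gives both estimates. In each case $K=O(|k|)$, while $\delta$ is of order $1$ in the first and of order $|k|$ in the second.

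By (\ref{eq:far1}), the $b_w^\varphi$ give a basis of solutions for every $k$. Their determinant in an $A$-basis of $\cH$ therefore has no zeros in $\bC^\times$, so it is a monomial in $q$. Its coefficient is a unit, because at $q=1$ we get the basis $W$ of $\cO W$.
\end{proof}

By (\ref{eq:far2}) and parallel transport, $\|Y(z;k)^{\pm1}\|\leq e^{O(|k|)}$ for $|k|\geq1$ and bounded $\arg k$, locally uniformly in $z$.

\begin{Proposition}\label{prop:shift}
There is a $W\times W$-equivariant matrix $\Delta(z;k)$, holomorphic in $z\in X$ and in $k$ near $\infty$, such that
$$Y(z;k+1)=\Delta(z;k)Y(z;k).$$
Locally on $X^\circ$ there are holomorphic functions $F_w$ with $dF_w=p_w$ such that, for $E_k=E(1+\gamma/k)$ and $F=\operatorname{diag}(F_w)$,
\begin{equation}\label{eq:diag}
E_{k+1}^{-1}\,\Delta\,E_k=e^F+O(k^{-2}).
\end{equation}
At $(\tau x,y)$ with $\tau\gg0$ we may take $F_w=\tau M_w+O(1/\tau)$.
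\end{Proposition}
\begin{proof}
Put $S(z;k)=\Psi(z;k+1)\Psi(z;k)^{-1}$. Since $k$ and $k+1$ give the same $q$, it is single-valued and equivariant on $X$. On the line $(tx,y)$ it satisfies
$$t\partial_tS=[tM+k\Omega,S]+\Omega S.$$
For imaginary $k$ the operator $k\ad\Omega$ is skew-adjoint, so $S=O(|t|^{-\|\Omega\|})$ as $t\to0$. By (\ref{eq:far1}), $S\to1$ as $t\to\infty$. Hence
$$S(tx,y;k)=1+\textstyle\sum_{n=1}^{\|\Omega\|}S_n(x,y;k)\,t^{-n}$$
for imaginary $k$, and so for all $k$. Also $\det S=1$, since $\tr\Omega=0$.

The error in the exponent of (\ref{eq:far1}) is holomorphic in $k$. By Cauchy's estimate, its values at $k$ and $k+1$ differ by $O((1+|k|)/\tau)$. So there is a constant $K$ such that $S$ is bounded for $|t|\geq K(1+|k|)$. It follows that $S_n$ is a polynomial in $k$ of degree at most $n$, and therefore $S(x,ky;k)$ is a polynomial in $1/k$.

Now $\Delta$ is $S(x,ky;k)$ followed by parallel transport from $ky$ to $(k+1)y$ at parameter $k+1$. The transport equation has matrix $M+(k+1)\Omega/(k+s)$ for $0\leq s\leq1$. Thus $\Delta$ is holomorphic at $k=\infty$, its determinant is independent of $k$, and
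$$\Delta(z;\infty)=e^{M+\Omega}S_\infty(z),\qquad S_\infty(\tau x,y)=1+O(1/\tau).$$

Write $E^{-1}\Delta E=\Delta_0+\Delta_1/k+\cdots$, and expand $d\Delta=(k+1)\Theta\Delta-k\Delta\Theta$ in powers of $k$. The order $k$ says that $\Delta_0=e^F$ is diagonal. The order $1$ gives $dF_w=p_w$ and $\Delta_1=\nu e^F+[\gamma,e^F]$ with $\nu$ diagonal. By Lemma \ref{lem:gaudin}(b) the matrix $[N,\Delta_1]$ has zero diagonal, so the diagonal part of the order $1/k$ gives $d\nu=0$. Thus $\nu$ is a locally constant invariant function on $\Sigma$, and it is a scalar by Lemma \ref{lem:gaudin}(a). It is zero because $\det\Delta$ is independent of $k$. This proves (\ref{eq:diag}). The last claim holds because $\tau M+\Omega$ has eigenvalue $\tau M_w+O(1/\tau)$ on the sheet $w$.
\end{proof}

\section{The canonical bases}

In this section we prove Theorem \ref{thm:basis}. Let $\tX^\circ$ be the preimage of $X^\circ$. The \emph{walls} in $\tX^\circ$ are given locally by
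$$\Im(F_u-F_w)\in2\pi\bZ\qquad(u\neq w).$$
Each is a smooth real-analytic hypersurface, since $p_u\neq p_w$. The \emph{chambers} are the components of their complement in $\tX^\circ$.

\subsection{Existence}
For $j\in\bZ$, a \emph{$j$-th half-plane} is a region $(-1)^j\Re k\geq k_0$, with the branch of $\arg k$ centred at $j\pi$.

\begin{Proposition}\label{prop:exist}
Let $z\in\tX^\circ$, and suppose that no $e^{F_u-F_w}$ lies in $(0,1)$. For each $j$ there is a unique $\bC[q^{\pm1}]$-basis $C^{(j)}$ of $\cH_\bC$ with
\begin{equation}\label{eq:pure}
Y(z;k)C_w^{(j)}=e^{kF_w}(\psi_w+o(1))
\end{equation}
as $k\to\infty$ in any $j$-th half-plane. It is locally constant on chambers.
\end{Proposition}
\begin{proof}
Take $j=0$; the other cases are the same, with $k$ replaced by $-k$ if $j$ is odd. Apply Lemma \ref{lem:birkhoff} to (\ref{eq:diag}) with $r=e^{F-F_w}$, for each $w$. We get a solution $Z=(E+o(1))e^{kF}$ of the difference equation, which is invertible for $\Re k\gg0$. The matrix $Y^{-1}Z$ and its inverse are periodic and of exponential growth, so they are Laurent polynomials in $q$. Let the $C_w^{(0)}$ be the columns of $Y^{-1}Z$. The difference equation extends (\ref{eq:pure}) to every right half-plane.

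Call $\Im F_w+2\pi n$ the \emph{frequency} of $q^nC_w^{(j)}$. On a vertical line, a term of frequency $\phi$ gives a solution of size comparable to $e^{-\phi\Im k}$. Since the $\psi_w$ are independent, looking at both ends of the line gives:
\begin{equation}\label{eq:freq}
\begin{gathered}
\text{if }\|Yh\|=O(|e^{kF'}|\,e^{\epsilon|k|})\text{ on a vertical line,}\\
\text{then each term of }h\text{ has frequency within }\epsilon\text{ of }\Im F'.
\end{gathered}
\end{equation}
Likewise $Yh=o(e^{kF'})$ forces $h=0$, which gives uniqueness.

In a chamber, distinct terms have distinct frequencies, and $C_w=C_w^{(0)}$ is holomorphic in $z$ with locally bounded degree. Write $YC_w=e^{kF_w}Ef$ and $p=\operatorname{diag}(p_u)$. Then
$$Y\,dC_w=e^{kF_w}E\big(df+Nf+k(p_w-p)f\big).$$
By (\ref{eq:freq}), $dC_w=\eta\,C_w$ for a scalar form $\eta$. Taking the $w$-component and letting $k\to\infty$ gives $\eta=N_{ww}=0$.
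\end{proof}

Put $C_w=C_w^{(0)}$. By (\ref{eq:freq}), the pure elements in a chamber are exactly the $aq^nC_w$. By equivariance, $(b,b')\in B\times B$ permutes the chambers, and carries an element $h$ pure at $z$ to the element $bhb'^{-1}$ pure at $(b,b')z$. It remains to prove integrality and to describe the walls.

Give a term $q^n$ in position $(u,w)$ of a matrix the frequency $\Im(F_u-F_w)+2\pi n$. Frequencies add under matrix multiplication. Regard bases as row vectors, and define $P_j$ by $C^{(j+1)}=C^{(j)}P_j$. Consecutive half-planes overlap, and there $e^{kF}P_je^{-kF}\to1$. Hence
\begin{equation}\label{eq:P}
\text{every term of }P_j^{\pm1}-1\text{ has non-zero frequency of sign }(-1)^j.
\end{equation}

\subsection{Integrality in one chamber}

\begin{Lemma}\label{lem:start}
In some chamber, the $\psi_w$ can be scaled so that every $C^{(j)}$ is an $A$-basis of $\cH$.
\end{Lemma}
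\begin{proof}
Choose $(x,y)$ so that the $M_w$ have distinct real parts and distinct imaginary parts. For fixed $k$, apply (S) to $\Psi(x,\tau y;k)$. This gives a basis $T^{(j)}$ of the specialised Hecke algebra. By (\ref{eq:far1}), for $\varphi=j\pi,\,(j+\frac12)\pi,\,(j+1)\pi$ the element $T_w^{(j)}-b_w^\varphi$ is a combination of the $b_u^\varphi$ with $\Re e^{i\varphi}M_u<\Re e^{i\varphi}M_w$.

The first and last of these orders are opposite. So for every $q$, the transition matrix between $b^{j\pi}$ and $b^{(j+1)\pi}$ is a product of two opposite unitriangular matrices. The minors which occur as denominators in its Gauss decomposition are then identically $1$, so both factors have entries in $A$. Thus $T^{(j)}$ comes from an $A$-basis of $\cH$. The transition matrix between $T^{(j-1)}$ and $T^{(j)}$ is unitriangular.

There are $\delta>0$ and arbitrarily large $\tau$ such that all $\tau\Im(M_u-M_w)$, $u\neq w$, have distance at least $\delta$ from $2\pi\bZ$. Work at such a point $(\tau x,y)$, where no off-diagonal term has frequency zero. By induction on the distance from the diagonal, as in the usual construction of the KL basis, we find unitriangular matrices $Q_j,Q_j'$ over $A$ with
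$$T^{(j)}Q_j=T^{(j-1)}Q_j'=:\widehat C^{(j)},$$
whose off-diagonal terms have frequencies of signs $(-1)^j$ and $(-1)^{j-1}$ respectively.

The expansion of $T^{(j)}$ in $b^{(j+1/2)\pi}$ is independent of $\tau$. So for large $\tau$, (\ref{eq:far2}) bounds $YT_w^{(j)}$ by $|e^{kF_w}|e^{O(|k|/\tau)}$ at the corresponding end of a vertical line. The two expressions for $\widehat C_w^{(j)}$ give the same bound for it at both ends. These estimates are uniform in $j$, since replacing $j$ by $j+2$ only multiplies the braids by a full twist. By (\ref{eq:freq}), for large $\tau$ we get $\widehat C_w^{(j)}=a_{w,j}C_w^{(j)}$ with $a_{w,j}\in\bC^\times$. The transition matrices of the $\widehat C^{(j)}$ also satisfy (\ref{eq:P}), so $a_{w,j}$ is independent of $j$. Absorb it into $\psi_w$.
\end{proof}

\subsection{Crossing a wall}\label{sect:wall}
A generic path meets the walls at points $z_0$ where the $e^{F_w}$ are distinct and all walls through $z_0$ coincide locally. Fix such a point. Say that $u\sim w$ if $\Im(F_u-F_w)(z_0)\in2\pi\bZ$. Changing the branches of the $F_w$, which multiplies basis elements by powers of $q$, we may assume that this number is zero whenever $u\sim w$.

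Each $\sim$-class has two total orders, by $\Re F$ at $z_0$ and by $\Im F$ just before the wall. The second is reversed after the wall. Consider constant matrices with ones on the diagonal and other entries in positions $u\sim w$. Let $\cU^+$ be the group of those supported on $\Re F_u<\Re F_w$, and $\cV^+$ the group of those supported on $\Im F_u>\Im F_w$ before the wall. Let $\cU^-$ and $\cV^-$ be their transposes. We use primes for objects after the wall.

\begin{Lemma}\label{lem:wall}
We have $C'^{(j)}=C^{(j)}U_j$, with $U_j\in\cU^+$ for even $j$ and $U_j\in\cU^-$ for odd $j$.
\end{Lemma}
\begin{proof}
Take $j=0$. Parallel transport between two points near $z_0$ has norm at most $e^{\epsilon|k|}$, with $\epsilon$ arbitrarily small. By (\ref{eq:freq}), $C_w'$ is a constant combination of the $C_u$ with $u\sim w$.

For $z$ before the wall and integers $k\geq k_1$, write $YC_w=e^{kF_w}E_kf(k)$. Then $f$ is a bounded solution of $f(k+1)=(r+Q(k))f(k)$, where $Q=O(k^{-2})$ uniformly near $z_0$. Sum this equation forwards from $k_1$ in the components with $|r_u|\leq1$, and backwards from infinity in the others. We get
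$$\sup_k|f_u(k)|\leq|f_u(k_1)|+\sup_k\|f(k)\|\sum_{k\geq k_1}\|Q(k)\|.$$
For large $k_1$ this bounds $f$ uniformly as $z\to z_0$, and then $f_w(k)=1+O(1/k)$ uniformly. So these two estimates hold at $z_0$ itself, both for $C_w$ and for $C_w'$. The numbers $|e^{F_u(z_0)}|$ with $u\sim w$ are distinct, so comparing growth in $k$ proves the claim.
\end{proof}

\begin{Lemma}\label{lem:integral}
If every $C^{(j)}$ is an $A$-basis of $\cH$, then every $U_j$ has entries in $\cO$.
\end{Lemma}
\begin{proof}
We use the standard fact that the multiplication maps
$$(\cU^+\cap\cV^\pm)\times(\cU^-\cap\cV^\pm)\to\cV^\pm,\qquad(\cU^+\cap\cV^-)\times(\cU^+\cap\cV^+)\to\cU^+$$
have polynomial inverses over $\bZ$. Write $[P]$ for the first factor of $P\in\cU^+\cU^-$.

Let $j$ be even; the odd case is symmetric. Write $\bar P_j$ for the part of $P_j$ of frequency zero at $z_0$. By (\ref{eq:P}), the matrices $\bar P_j,\bar P_{j-1}'$ lie in $\cV^+$, and $\bar P_j',\bar P_{j-1}$ lie in $\cV^-$. Put
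$$a_+=[\bar P_j],\qquad a_-=[\bar P_{j-1}^{-1}],\qquad a_-'=[\bar P_j'],\qquad a_+'=[(\bar P_{j-1}')^{-1}],$$
so that $a_\pm,a_\pm'\in\cU^+\cap\cV^\pm$. The identities $\bar P_i=U_i\bar P_i'U_{i+1}^{-1}$ give $a_+=U_ja_-'$ and $a_-=U_ja_+'$. Hence
\begin{equation}\label{eq:recipe}
a_+^{-1}a_-=(a_-')^{-1}a_+',\qquad U_j=a_+(a_-')^{-1}.
\end{equation}
The matrices $a_\pm$ have entries in $\cO$. By the first equation so does $a_-'$, and by the second so does $U_j$.
\end{proof}

Any chamber can be joined to that of Lemma \ref{lem:start} by a generic path in $\tX^\circ$. Continuing $F_w$ and $\psi_w$ along it and applying Lemmas \ref{lem:wall} and \ref{lem:integral} completes the proof of Theorem \ref{thm:basis}.

\subsection{Limit chambers}\label{sect:limit}
The pullback of $\Theta$ by $(x,y,t)\mapsto(x,ty)$ is $\theta+t\,dM+(\Omega+tM)\,d\log t$. Its coefficients have eigenvalues which are algebraic and bounded near $t=0$. So any point outside a proper algebraic subset of $X$ has a neighbourhood $U$ on which there are convergent expansions
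\begin{equation}\label{eq:puiseux}
F_w(x,ty)=\omega_w\log t+\textstyle\sum_{n\geq0}F_{w,n}(x,y)\,t^{n/l},\qquad dF_{w,0}=\lambda_w+\mu_w,
\end{equation}
for some $l$. The $\omega_w$ are the eigenvalues of $\Omega$ on $\bC W$, with multiplicity.

Let $u\neq w$. If $F_{u,0}-F_{w,0}$ is not constant, shrink $U$ so that its imaginary part stays away from $2\pi\bZ$. Otherwise $\omega_u=\omega_w$, and there is a first $n>0$ with $F_{u,n}\neq F_{w,n}$. This difference is homogeneous of degree $n/l$ in $y$, so it is not constant, and we shrink $U$ so that its imaginary part stays away from $0$. The points $(x,ty)$ with $(x,y)\in U$ and $0<t<t_0$ then lie in one chamber. The chambers obtained in this way are the \emph{limit chambers}.

\section{The KL basis as a canonical basis}

In this section we prove Theorem \ref{thm:KL}. Let $W$ be a Coxeter group with fundamental chamber $V_+$, and identify $V$ with $V^*$ by the invariant bilinear form. Take $(m_{H,0},m_{H,1})=(c_H,-c_H)$ with $c_H>0$. The KL basis element $C_w^{KL}$ is characterised by
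\begin{equation}\label{eq:KLdef}
C_w^{KL}\in\Big(T_w+\sum_uq\bZ[q]\,T_u\Big)\cap\Big(\overline{T_w}+\sum_uq^{-1}\bZ[q^{-1}]\,\overline{T_u}\Big),
\end{equation}
where $T_w$ and $\overline{T_w}=T_{w^{-1}}^{-1}$ are the positive and negative lifts of $w$ to $B$ \cite{KL,Lu}.

The set $X_\bR=V_+\times(-V_+)$ lies in $\cD$, and we lift it to $\widetilde\cD$. On it the components of $\Theta$ are real symmetric matrices with a cyclic vector, so $X_\bR\subset X^\circ$. The forms $p_w$ are real there, so the last claim of Proposition \ref{prop:shift} shows that the $F_w$ are real on $X_\bR$.

Let $z\in X_\bR$, and let $\xi$ be a real tangent vector for which the $p_w(\xi)$ are distinct. The \emph{wedge} at $(z,\xi)$ consists of the points $z'+is\xi'$, with $z',\xi'$ real and close to $z,\xi$, and $s>0$ small. It lies in one chamber. Call a chamber \emph{good} if each $C_w$ is a constant multiple of $C_w^{KL}$.

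\begin{Lemma}\label{lem:farKL}
For some $(z,\xi)$, the wedges at $(z,\pm\xi)$ lie in good chambers.
\end{Lemma}
\begin{proof}
Let $(x,y)\in X_\bR$. The ray $x+se^{-i\varphi}x$ is regular for $|\varphi|\leq\pi/2$, so in Proposition \ref{prop:braids} we may take $b_1^\varphi=1$ for these $\varphi$. For $\varphi=\pm\pi/2$ take $\xi_w=\mp iwx$. Then $b_w^\varphi$ is represented by a path from $x$ to $wx$ with imaginary part in $\mp wV_+$. Along it, each positive root that changes sign passes through the upper (resp.\ lower) half-plane. Thus $b_w^{\pi/2}=T_w$ and $b_w^{-\pi/2}=\overline{T_w}$.

Choose a real $\xi\in V$ such that the numbers $\langle\xi,wy\rangle$ are distinct and lie in $(-\pi,\pi)$. At $(\tau x+i\xi,y)$ we have $\Im F_w=\langle\xi,wy\rangle+O(1/\tau)$. By (\ref{eq:far2}) and (\ref{eq:KLdef}),
$$\|YC_w^{KL}\|\leq|e^{kF_w}|\,e^{O(|k|/\tau)}$$
at both ends of a vertical line. By (\ref{eq:freq}), this point lies in a good chamber for large $\tau$. Since $p_w(\xi)=\langle\xi,wy\rangle+O(1/\tau)$, the points $(\tau x+is\xi,y)$ with $0<s\leq1$ lie in the same chamber. The same argument applies to $-\xi$.
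\end{proof}

\begin{Lemma}\label{lem:wedge}
If the wedges at $(z,\pm\xi)$ lie in good chambers, then so does every point near $z$ which is not on a wall.
\end{Lemma}
\begin{proof}
Let $k\to\infty$ along a vertical line. The functions $|k|^{-1}\log\|e^{-kF_w}YC_w^{KL}\|$ are plurisubharmonic and uniformly bounded above near $z$. On the two wedges their upper limit is at most $0$. For a complex vector $\eta$ with $\|\eta\|\leq1$, consider the disc
$$\zeta\mapsto z+\delta\zeta\xi+\delta^2(1-\zeta^2)\eta,\qquad|\zeta|\leq1.$$
For small $\delta$ its boundary lies in the two wedges, except at $\zeta=\pm1$. By the mean value inequality and Fatou's lemma, the upper limit is at most $0$ at the centre $z+\delta^2\eta$. Now apply (\ref{eq:freq}).
\end{proof}

The set of $z\in X_\bR$ for which the conclusion of Lemma \ref{lem:wedge} holds is open, and it is non-empty by Lemma \ref{lem:farKL}. It is also closed: a wedge at a limit point meets every neighbourhood of the nearby real points, so it lies in a good chamber, and Lemma \ref{lem:wedge} applies. Hence this set is all of $X_\bR$.

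Finally, choose $z\in X_\bR$ near which (\ref{eq:puiseux}) holds. The $F_{w,n}$ are real on $X_\bR$. For $u\neq w$, consider the first non-constant difference $F_{u,n}-F_{w,n}$. For generic $z$ and real $\xi$, all these have non-zero derivative along $\xi$. Then for $(x,y)$ in a small wedge at $(z,\xi)$ and $0<t<t_0$, the points $(x,ty)$ lie in a single chamber. It is a good limit chamber, which proves Theorem \ref{thm:KL}.

\section{Cells via the canonical basis}

In this section we prove Theorem \ref{thm:cells}. Keep the notation of Section \ref{sect:limit}. We first remove the term $dM$ by a gauge transformation. Put $G=\sum_{n\geq0}G_n$, where
$$G_0=1,\qquad(n-k\ad\Omega)G_n=kMG_{n-1}.$$
The poles in $k$ lie in $\frac1m\bZ$ for some integer $m$. Suppose that $k$ stays a fixed distance from this set. For each $n$, consider the distance from $n$ to the spectrum of $k\ad\Omega$. The $i$-th smallest of these distances is at least a constant times $i$. Hence $\|G_n\|\leq(K|k|\,\|M\|)^n/n!$. The inverse of $G$ satisfies a similar recursion, so
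\begin{equation}\label{eq:G}
\|G(x,ty;k)^{\pm1}\|\leq e^{K't|k|}.
\end{equation}

Put $J=G^{-1}Y$. By construction $J(x,ty;k)=t^{k\Omega}J(x,y;k)$. The $x$- and $y$-components of $dJ\cdot J^{-1}$, pulled back as in Section \ref{sect:limit}, are power series in $t$ killed by $t\partial_t-k\ad\Omega$. They are therefore constant in $t$, and
$$dJ=k\theta J.$$
In particular $J(\pi h)=q^{-\Omega}Jh$, where $\pi$ is the full twist. This proves the assertion about its eigenvalues made before Theorem \ref{thm:cells}, and shows that $I_\omega$ has rank $\#\{w\mid\omega_w\geq\omega\}$.

\begin{Lemma}\label{lem:ideal}
The ideal $I_\omega$ is spanned by the $C_w$ with $\omega_w\geq\omega$.
\end{Lemma}
\begin{proof}
Let $h\in I_\omega$, let $k>0$ be irrational, and put $f(t)=t^{-k(\omega-1/2)}Y(x,ty;k)h$. Then $f\to0$ as $t\to0$. Let $Q(f)=\sum_{\omega'\geq\omega}\|e_{\omega'}f\|^2-\sum_{\omega'<\omega}\|e_{\omega'}f\|^2$, and fix $t_1$ with $\|t_1M\|\leq1/4$. Since $\Omega$ has integer eigenvalues, $t\partial_tQ(f)\geq\frac k2\|f\|^2$ for $t\leq t_1$. Hence
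$$\frac k2\int_0^{t_1}\|f\|^2\,\frac{dt}t\leq\|f(t_1)\|^2.$$
The equation for $f$ has coefficients $O(k)$ in the variable $\log t$. So $\|f(t)\|\leq e^{Kk}$ for large $k$, with $K$ independent of $t\leq t_1$.

If $\omega_w<\omega$ and $t$ is small, then $\Re F_w(x,ty)>(\omega-\frac12)\log t+K$. Letting $k\to\infty$ in a coset of $\bZ$ and using (\ref{eq:pure}), we see that the coefficient of $C_w$ in $h$ vanishes at $q=e^{2\pi ik}$. So this coefficient is zero. Thus $I_\omega$ lies in the stated span. It is saturated and has the same rank, so they are equal.
\end{proof}

In the basis $\{C_w\}$ the matrix $J$ is now block triangular. Let $J_\omega$ be its diagonal block, with columns $j_w=e_\omega JC_w$ for $\omega_w=\omega$. Put $F_0=\operatorname{diag}(F_{w,0})$.

\begin{Lemma}\label{lem:leading}
For $(x,y)\in U$, the matrices $J_\omega^{\pm1}$ are holomorphic for $\Re k>0$. For each $\epsilon>0$,
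$$\|(J_\omega e^{-kF_0})^{\pm1}\|=O(e^{\epsilon|k|})\qquad(\Re k\geq1).$$
\end{Lemma}
\begin{proof}
By triangularity, $j_w=\lim_{t\to0}t^{-k\omega}Y(x,ty;k)C_w$. Likewise the $w$-th row of $J_\omega^{-1}$ is the limit of the $w$-th row of $t^{k\omega}Y(x,ty;k)^{-1}$. Both limits are uniform on small circles around the points of $\frac1m\bZ_{>0}$, so they are holomorphic inside these circles.

For fixed small $t$, use $J=t^{-k\Omega}G(x,ty;k)^{-1}Y(x,ty;k)$. The estimate outside the circles follows from (\ref{eq:pure}), (\ref{eq:puiseux}) and (\ref{eq:G}). Inside them it follows from the maximum principle.
\end{proof}

\begin{Proposition}\label{prop:cell}
Let $\Gamma$ be the right CM cell with eigenvalue $\lambda$. For $\Re k\geq1$, the span $\Lambda_\Gamma$ of $\{j_w\mid w\in\Gamma\}$ is a right ideal of $\bC W$ isomorphic to $E_\lambda$.
\end{Proposition}
\begin{proof}
Evaluating $\lambda$ on the Euler field shows that $\omega_w=\omega$ is constant on $\Gamma$. Fix $y$ and $g\in W$, and let $f(k)$ be the $(u,w)$ entry of $J_\omega^{-1}R(g)J_\omega$. It is independent of $x$, because $R(g)$ commutes with the $x$-components of $\theta$. By Lemma \ref{lem:leading},
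$$f(k)=O\big(|e^{k\Phi(x)}|\,e^{\epsilon|k|}\big),\qquad\Phi=F_{w,0}-F_{u,0},$$
for every $x$ in an open set. If $\lambda_u\neq\lambda_w$, we can choose $x,x'$ with $\Im\Phi(x)\neq\Im\Phi(x')$. Then $f(k)e^{-k(\Phi(x)+\Phi(x'))/2}$ decays exponentially at both ends of $\Re k=1$, so $f=0$ by (C). Thus $\Lambda_\Gamma$ is a right ideal. By continuity its character is independent of $k$.

To identify it, fix a generic $x$ and a direction $\xi\in V$ such that distinct eigenvalues $\lambda$ have distinct $\Re\lambda(\xi)$. Let $a\in\bR$ differ from all these numbers. Let $\Lambda_<$ and $E_<$ be the sums of the $\Lambda_\Gamma$ and of the $E_\lambda$ with $\Re\lambda(\xi)<a$, and let $E_>$ be the sum of the other $E_\lambda$. There is a Hermitian form $Q$, positive on $E_>$, with $\Re Q((\theta(\xi)-a)v,v)>0$ for all $v\neq0$. This inequality persists along a short segment $x+s\xi$, $0\leq s\leq\delta$.

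For real $k>0$, let $\mathcal T$ be $e^{-ka\delta}$ times the parallel transport of $k\theta$ along this segment. It increases $Q$, so it is bounded below on $E_>$ uniformly in $k$. By Lemma \ref{lem:leading}, if $\delta$ is small then its norm on $\Lambda_<$ tends to $0$ as $k\to\infty$. So $\Lambda_<\cap E_>=0$ for large $k$, and $\Lambda_<$ embeds in $\bC W/E_>\cong E_<$. The dimensions agree, so $\Lambda_<\cong E_<$. Now vary $a$.
\end{proof}

The map $J$ carries right multiplication in $\cH$ to the monodromy of $k\theta$ in the variable $y$, which lies in $R(\bC W)$. So $\{C_w\mid w\in\Gamma\}$ spans a right submodule of $\gr\cH$, namely the monodromy representation with coefficients in $E_\lambda$. The character of this monodromy representation is entire in $k$, and at $k=0$ it is the character of $E_\lambda$. This proves part (2) for right cells, and exchanging $x$ and $y$ proves it for left cells.

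If $\Gamma$ runs over the right cells in the two-sided cell of $\cF$, then the $\Lambda_\Gamma$ sum to the two-sided ideal $\bigoplus_{E\in\cF}\operatorname{End}(E)$ of $\bC W$. The same argument now gives part (3), and completes the proof of Theorem \ref{thm:cells}.

\section{The long cycle action on the canonical basis}

In this section we prove Theorem \ref{thm:cycle}. The required chamber lies near a special line, so we first extend part of Theorem \ref{thm:cells} beyond limit chambers.

\begin{Lemma}\label{lem:twosided}
Let $U\subset\tX$ be a relatively compact open set. If $t$ is small and has bounded argument, then parts (1) and (3) of Theorem \ref{thm:cells} hold in every chamber containing a point $(x,ty)$ with $(x,y)\in U$.
\end{Lemma}
\begin{proof}
Enlarge $U$ so that it is connected. The derivative $t\partial_tF_w$ is an eigenvalue of $\Omega+tM$, so it lies within $\|tM\|$ of an integer $\omega_w$. Since $\Delta(z;\infty)^{\pm1}$ is bounded on compact sets, it follows that
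$$\Re F_w=\omega_w\log|t|+O(1)$$
uniformly on $U$. Thus $\Re F_u\leq\Re F_w$ implies $\omega_u\geq\omega_w$ in our region. Join the given point to a limit chamber by a generic path in this region, and transport the two-sided cells along it.

The proofs in the previous section apply to every $C^{(j)}$, with the order on the $\omega$ reversed for odd $j$. They show that the central idempotent of $\cF$ in $\bC W$ corresponds under $J$ to a central idempotent of $\cH\otimes_A\bC(q)$. By analytic continuation in $k$, it is the same for all $j$. Let $\mathbf e_j$ be its matrix in the basis $C^{(j)}$. In the limit chamber $\mathbf e_j$ is block triangular for $\omega$, in opposite senses for even and odd $j$. Its block diagonal part is the coordinate projection $\mathbf p$ onto the two-sided cell of $\cF$.

Consider a wall on the path, with the notation of Section \ref{sect:wall}. By Lemma \ref{lem:wall}, $U_j$ preserves the filtration by $\omega$. It remains to show that its block diagonal part $U_j^d$ commutes with $\mathbf p$. We take $j$ even, the odd case being symmetric.

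Order $W$ compatibly with $\Re F(z_0)$. By (\ref{eq:P}), $P_j$ has a Gauss decomposition $P_j=\mathbf a\mathbf b$ over $\bC((q))$ with $\mathbf a$ unitriangular, and the part of $\mathbf a$ of frequency zero is $a_+$. The matrix
$$\mathbf a^{-1}\mathbf e_j\mathbf a=\mathbf b\,\mathbf e_{j+1}\mathbf b^{-1}$$
is block triangular in both senses. Comparing diagonal blocks shows that $\mathbf p$ commutes with $\mathbf a^d\mathbf b^d$. By uniqueness of the Gauss decomposition it commutes with $\mathbf a^d$, and hence with $a_+^d$. The same argument for $P_{j-1}^{-1}$, over $\bC((q^{-1}))$, shows that it commutes with $a_-^d$. By uniqueness of the factorisation in (\ref{eq:recipe}), it commutes with $U_j^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
Let $y$ be the Hermitian dual of $-x$, and lift $(x,y)$ to $\widetilde\cD$. The path $(e^{i\varphi}x,e^{-i\varphi}y)$, $0\leq\varphi\leq2\pi/d$, stays in $\widetilde\cD$ and ends at $(\beta,\beta)(x,y)$. Solutions are constant along it, also after rescaling $y$. So at every point $z=(x,ty)$ we have
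\begin{equation}\label{eq:conj}
Y(z;k)(\beta h\beta^{-1})=g\,\big(Y(z;k)h\big)\,g^{-1}.
\end{equation}

All but finitely many of these points lie in $X^\circ$. Label the sheets by continuing along this line from $t=\infty$. Conjugation by $g$ normalises the span of the components of $\Theta$, so it permutes the eigenlines. Letting $t\to\infty$ shows that it takes the sheet $w$ to $gwg^{-1}$, and that a power of $g$ which fixes a sheet acts trivially on its eigenline. By (\ref{eq:conj}) it commutes with $\Delta$. We can therefore choose $\psi_w$ and $F_w$ with
$$g\psi_wg^{-1}=\psi_{gwg^{-1}},\qquad F_w=F_{gwg^{-1}}.$$

If $e^{F_u-F_w}$ is constant on the line, then it equals $1$ by the last claim of Proposition \ref{prop:shift}. So Proposition \ref{prop:exist} applies at $z$ for generic complex $t$, and we take such a $t$ small. Uniqueness in that proposition, together with (\ref{eq:conj}), gives $\beta C_w\beta^{-1}=C_{gwg^{-1}}$.

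The point $z$ may lie on walls. Choose a tangent vector $\xi$ such that the $\Im p_w(\xi)$ are distinct. Then $z+s\xi$ lies in one chamber for small $s>0$, and (\ref{eq:gap}) holds uniformly as $s\to0$. By Lemma \ref{lem:birkhoff}, the basis at $z$ is the canonical basis of this chamber up to scalars. Rescale one element in each orbit to its integral normalisation, and rescale its conjugates by the same scalar. Since conjugation by $\beta$ preserves $\cH$, the result is an $A$-basis. Lemma \ref{lem:twosided} gives the remaining claims.
\end{proof}

For $S_n$ with $m_{H,0}=1$ the CM families are singletons \cite{Go}, and the long cycle $c$ has a regular eigenvector with eigenvalue $\zeta=e^{2\pi i/n}$. Let $f^\lambda(q)$ be the fake degree of $S^\lambda$, so that $c^i$ has trace $f^\lambda(\zeta^i)$ on $S^\lambda$ \cite{Sp}. Setting $q=1$ in Theorem \ref{thm:cycle} gives:

\begin{Corollary}\label{cor:csp}
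The two-sided cells $\Gamma_\lambda\subset S_n$ of Theorem \ref{thm:cycle} are stable under conjugation by $c$. For every $\lambda\vdash n$, the elements $\{C_w\mid w\in\Gamma_\lambda\}$ give a basis of $S^\lambda\otimes S^\lambda$ on which
$$c\cdot C_w=C_{cwc^{-1}}.$$
In particular, $c^i$ commutes with exactly $f^\lambda(\zeta^i)^2$ elements of $\Gamma_\lambda$.
\end{Corollary}

The existence of a partition of $S_n$ with these cyclic sieving properties was proved by character theory in \cite{APRU}. The corollary produces one from the cells of a canonical basis.

\begin{eg}
For $n=3$ the cells have sizes $1$, $4$ and $1$. The two singletons are fixed by conjugation, so they are powers of $c$; for the KL basis they are $1$ and $w_0$. Thus $\Gamma_{(2,1)}$ consists of the three transpositions and the remaining power of $c$. The long cycle permutes the first three basis vectors cyclically and fixes the last. Its trace is $1=(\zeta+\zeta^2)^2$.
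\end{eg}

\end{document}
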